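# The tempered fundamental group of a Shimura variety

Claude

*Autonomous unpublished manuscript*

## Introduction

### The problem

**Tempered coverings in higher dimension.** The Berkovich space of a smooth connected variety $V$ over $\mathbf C_p$ has finite étale coverings, classified by $\pi_1^{\rm alg}(V)$, and topological coverings, classified by a discrete group $\pi_1^{\rm top}(V)$. André's tempered fundamental group $\pi_1^{\rm temp}(V)$ combines the two [An]. To compute it, one has to know $\pi_1^{\rm top}$ of every finite étale covering of $V$. This includes the wild coverings, which in dimension at least two have no known semistable model in general.

For a hyperbolic curve the topological groups grow without bound, and this is the source of tempered anabelian geometry. Mochizuki recovers the graph of the stable reduction from the tempered group [Mo], Lepage recovers its metric for Mumford curves [Le], and Tsujimura recovers the curve in genus zero over $\overline{\mathbf Q}_p$ [Ts].

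Much less is known in higher dimension. Lepage proves birational invariance and a Künneth formula, treats abelian varieties, and describes the prime-to-$p$ variant in the case of polystable reduction [Le]. To our knowledge, the full tempered group has not been determined for any variety whose algebraic fundamental group is not virtually solvable.

**Shimura varieties.** Shimura varieties give classical examples of infinite topological coverings. Modular curves acquire loops when $p$ divides the level. At certain ramified primes, unitary Shimura varieties of any dimension are uniformized by Drinfeld's space [RZ]. Harris has related the topology of Berkovich Shimura varieties to their weight zero cohomology [Har].

Neither cohomology nor the congruence subgroup property determines $\pi_1^{\rm top}$. The latter property only describes its finite quotients. There is no comparison map from the arithmetic group to $\pi_1^{\rm top}$, and no a priori reason for $\pi_1^{\rm top}$ to be residually finite.

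### Contents of the paper

Throughout, $(G,X)$ is a Shimura datum of Hodge type such that $G^{\rm ad}$ is $\mathbf Q$-simple, and $p$ is a prime at which $G$ is unramified. We assume $p$ odd, except for the Siegel datum, where $p$ is arbitrary. **No condition is imposed on the level at $p$.**

**Topological coverings.** The main result is the following.

*Suppose that $\dim X\ge3$, or that $\dim X=2$ and the basic locus is finite. Let $K\subset G(\mathbf A_f)$ be a neat compact open subgroup, and let $S$ be a connected component of ${\rm Sh}_K(G,X)$ over $\mathbf C_p$. Then $\pi_1^{\rm top}(S)$ is finite, and the universal topological covering of $S$ is a component of ${\rm Sh}_{K'}(G,X)$ for an open subgroup $K'\subset K$* (Theorem 5.4).

This covers compact and non-compact varieties. It also covers ball quotients, for which the congruence subgroup property can fail.

**The tempered group.** When that property holds, the theorem computes the tempered group.

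*If moreover $S$ has the congruence subgroup property, then every connected tempered covering of $S$ is finite, and $\pi_1^{\rm temp}(S)=\pi_1^{\rm alg}(S)$* (Theorem 6.1).

For the moduli space $\mathcal A_{g,N}$ of principally polarized abelian varieties with symplectic level $N$ structure, we obtain a complete answer.

*For all $g\ge2$, $N\ge3$ and all primes $p$, the Berkovich space of $\mathcal A_{g,N}$ is simply connected, and*
$$\pi_1^{\rm temp}(\mathcal A_{g,N})\simeq\ker\big({\rm Sp}_{2g}(\widehat{\mathbf Z})\to{\rm Sp}_{2g}(\mathbf Z/N)\big)$$
(Corollary 6.2).

For $g=1$, by contrast, the tempered group is not locally compact (cf. [An, III.2.3.12]). We also deduce that the tempered group of a Shimura variety does not in general determine its dimension (Corollary 6.3).

**Method.** We use no model at deep level. Instead we use Scholze's Hodge–Tate period map from the infinite level Shimura variety to a flag variety [S1]. Its fibres are Igusa varieties, by Caraiani–Scholze [CS], Zhang [Zh] and Daniels–van Hoften–Kim–Zhang [DHKZ]. The components of non-basic Igusa varieties were determined by Kret–Shin [KS] and van Hoften–Xiao [HX].

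We first show that every topological covering is equivariant for a group of Hecke operators prime to $p$. We then show that every equivariant covering descends to the flag variety, where it is trivial by Lepage's van Kampen theorem for curves. This division is modelled on the congruence subgroup problem, where one first proves that the congruence kernel is central and then computes it [PR].

### Open questions

- We do not treat surfaces whose basic locus is a curve, such as Hilbert modular surfaces at inert primes. Does the theorem hold for them?
- At ramified primes, is uniformization by Drinfeld spaces the only source of infinite topological coverings in dimension at least two?
- Our method does not apply to non-congruence coverings. It therefore leaves open the full tempered group of a ball quotient.

### Plan

Section 1 states the results that we use. Section 2 shows that $\pi_1^{\rm top}(S)$ is generated by the loops of a curve avoiding the basic locus. Section 3 describes the fibres of the period map. Section 4 constructs the Hecke action, and Section 5 carries out the descent. Section 6 gives the applications to the tempered group.

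## 1. Preliminaries

Put $C=\mathbf C_p$, with ring of integers $O$ and residue field $k$. We write $C'$ for a variable complete algebraically closed extension of $C$. Analytic spaces are strictly analytic Berkovich spaces.

### 1.1. Topological coverings and tempered coverings

We use the following facts.

- The analytification of a smooth variety is locally contractible [Be3, Thm. 9.1]. Passing to a dense Zariski open subset does not change $\pi_1^{\rm top}$ [An, III.1.1.4].
- For a smooth projective connected curve over a complete field, $\pi_1^{\rm top}$ is free of finite rank ([Be1, §4.3], [Be3, Cor. 8.5]).
- Over a complete algebraically closed field of any characteristic, the generic fibre of a connected quasi-compact smooth formal scheme is contractible [Be3, Thm. 5.2].

The tempered group is
$$\pi_1^{\rm temp}(V)=\varprojlim_i{\rm Gal}(V_i^\infty/V),\tag{1}$$
where $V_i$ runs through a cofinal system of pointed finite Galois coverings of $V$, and $V_i^\infty$ is the universal topological covering of $V_i$ [An, III.2.1.5]. Finite étale coverings of $V^{\rm an}$ are algebraic [Lü].

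Let $\Delta$ be a discrete group.

**Proposition 1.1** (Lepage). *Every $\Delta$-torsor on the étale site of the Berkovich line $\mathbf P^1_{C'}$ is trivial.*

*Proof.* By [Le, Cor. 2.1.2], a locally constant étale sheaf on a compact good analytic curve is a tempered covering. The projective line has no non-trivial finite étale covering and is simply connected. ∎

From now on, a *$\Delta$-torsor* on a topological space means a covering space with a right action of $\Delta$ that is simply transitive on the fibres. We use two elementary facts about compact Hausdorff spaces.

**(T1)** On a cofiltered limit $T=\varprojlim T_i$, torsors and their sections come from some $T_i$, and are unique after increasing $i$. This applies to a closed subset, viewed as the limit of its compact neighbourhoods.

**(T2)** Let $T'\to T$ be surjective and let $\Omega$ be a torsor on $T$. A section of $\Omega$ over $T'$ that is constant on the fibres descends to $T$. The condition is automatic if the fibres are connected.

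### 1.2. The Berkovich space of a diamond

A *geometric point* of a spatial diamond $D$ over $C$ is a map ${\rm Spd}(C',O_{C'})\to D$. The Berkovich space $[D]$ is the set of geometric points, two being identified if a third factors through both. It is compact Hausdorff [S2, §13].

The functor $D\mapsto[D]$ commutes with cofiltered limits, and it sends a compact analytic space to its underlying topological space. The maps
$$[D_1\times_DD_2]\to[D_1]\times_{[D]}[D_2]$$
are surjective. In particular, each fibre of $[D_1]\to[D]$ is the image of the Berkovich space of a geometric fibre.

Let $B$ be the analytification of a projective variety, and let $b\in B$. The *minimal* geometric point $\bar b$ over $b$ is the one whose field is the completed algebraic closure of $\mathcal H(b)$. By an *étale neighbourhood* $N$ of $\bar b$ we mean an affinoid neighbourhood of a lift of $\bar b$ in a space étale over $B$. Its image is a neighbourhood of $b$. By [Be2, Thm. 3.4.1], the limit of these $N$ has the same geometric points as $\bar b$. So for $D$ spatial over $B$,
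$$[D_{\bar b}]=\varprojlim_N\,[D_N].\tag{2}$$

### 1.3. Shimura varieties

Put $d=\dim X$. We fix an embedding of $\overline{\mathbf Q}$ in $C$ and regard ${\rm Sh}_K$ as a variety over $C$. Levels are always neat. Let $\rho:G^{\rm sc}\to G$ be the simply connected cover of the derived group, and let $G(\mathbf Q)_+\subset G(\mathbf R)_+$ be the inverse images of the identity component of $G^{\rm ad}(\mathbf R)$.

**Components.** The set $\pi_0=\varprojlim_K\pi_0({\rm Sh}_K)$ is a torsor under the compact abelian group $G(\mathbf A_f)/\overline{G(\mathbf Q)_+}$, in which $G^{\rm sc}(\mathbf A_f)$ has trivial image [De, 2.1.14–2.1.15]. Let $\Xi$ be the character group of this compact group. The locally constant complex functions on $\pi_0$ have a basis $(e_\chi)_{\chi\in\Xi}$ of nowhere vanishing eigenfunctions.

Since $G$ is unramified at $p$, the group $G(\mathbf Q)_+$ is dense in $G(\mathbf Q_p)$ (cf. [KS, §1.3]). Hence distinct elements of $\Xi$ have distinct restrictions to $G(\mathbf A_f^p)$.

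Fix an element of $\pi_0$. It gives a tower $(S_K)$ of connected varieties with finite étale transition maps. Put $\widetilde S=\varprojlim S_K^{\rm an}$.

**The Hecke group.** Choose a prime $\ell\ne p$ at which $G^{\rm sc}$ is split, and put
$$H=G^{\rm sc}(\mathbf Q_\ell).$$
This group acts continuously on $\widetilde S$, and we write the action on the left. It is compactly generated.

*Every continuous homomorphism from $H$ to a discrete group is trivial.* Indeed, an open normal subgroup contains a neighbourhood of $1$ in each root group. Conjugating by the torus, it contains all the root groups, and these generate $H$.

**The model at hyperspecial level.** Fix $K_0=K_{0,p}K_0^p$, with $K_{0,p}$ hyperspecial and $K_0^p$ small. The variety ${\rm Sh}_{K_0}$ has a smooth model $\mathscr S$ over $O$ [Ki]. Its special fibre has a Newton stratification, indexed by the finite set $B(G,\mu^{-1})$. The basic stratum is closed, and the dimension formula of [Ham] shows that it has dimension at most $d/2$. For the Siegel case, including $p=2$, see [LO].

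We assume from now on:

$$\textit{the basic locus has codimension at least }2\textit{ in }\mathscr S_k.\tag{$*$}$$

By the bound just given, $(*)$ holds whenever $d\ge3$.

The model $\mathscr S$ has a projective minimal compactification whose boundary strata are flat over $O$ ([MP, Thm. 5.2.11]; [FC, Ch. V] in the Siegel case). As $G^{\rm ad}$ is simple and $d\ge2$, the boundary has codimension at least $2$ in the generic fibre [BB]. By flatness, the same holds in the special fibre.

### 1.4. The period map and Igusa varieties

For $K\subset K_0$, let ${\rm Sh}_K^\circ$ be the compact analytic domain of points that have a reduction in $\mathscr S_k$. Define $S_K^\circ$ likewise. Consider the spatial diamonds
$$\mathbf Y=\varprojlim_K{\rm Sh}_K^\circ,\qquad Y=\varprojlim_KS_K^\circ .$$
The group $G(\mathbf A_f^p)$ acts on $\mathbf Y$. The space $[Y]$ is a fibre of $[\mathbf Y]\to\pi_0$, and it is a compact $H$-stable subset of $\widetilde S$.

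The Hodge–Tate period map $q:\mathbf Y\to\mathcal F$ has values in a flag variety $\mathcal F$ of $G_C$ and is invariant under $G(\mathbf A_f^p)$. For $T\to\mathcal F$, we write $\mathbf Y_T$ and $Y_T$ for the fibre products.

There is also a map $\mathcal F\to{\rm Bun}_G$ to the stack of $G$-bundles on the Fargues–Fontaine curve. It has the following properties ([CS, §§3.5, 4.3], [FS, III.4.5], [DHKZ]).

- At a geometric point of $\mathcal F$, the bundle is isomorphic to $\mathcal E_b$ for a unique $b\in B(G,\mu^{-1})$. The class at $q(y)$ is the Newton class of the reduction of $y$.
- The locus $U\subset\mathcal F^{\rm an}$ where $b$ is the basic class $b_0$ is open.
- Over $U$, the isomorphisms with $\mathcal E_{b_0}$ form a pro-étale torsor $\mathcal M$ under $J=J_{b_0}(\mathbf Q_p)$.

Let ${\rm Ig}^b$ be the perfect Igusa variety over $k$, at infinite level away from $p$. The group $G(\mathbf A_f^p)$ acts on it. We need three theorems.

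**Theorem 1.2** ([DHKZ, Thm. I and §§4–5]). *The map $q$ is the base change of a map ${\rm Igs}\to{\rm Bun}_G$. The fibre of the latter over $\mathcal E_b$ is ${\rm Ig}^{b,\diamond}$ up to canonical compactification, compatibly with $G(\mathbf A_f^p)$.*

Canonical compactification does not change geometric points in our sense. So if $T\to\mathcal F$ is a spatial diamond over which the bundle is identified with $\mathcal E_b$, there is an equivariant homeomorphism
$$[\mathbf Y_T]\simeq[{\rm Ig}^{b,\diamond}\times_kT].\tag{3}$$

**Theorem 1.3** ([KS, Thm. A and §§6.1–6.2]). *Let $b\ne b_0$. Up to perfection, ${\rm Ig}^b$ is a cofiltered limit of smooth $k$-varieties along finite étale maps. As a representation of $G(\mathbf A^p_f)$, its space of locally constant functions is isomorphic to $\bigoplus_{\chi\in\Xi}\chi$.*

**Theorem 1.4** (basic uniformization; [XZ, §7.2], see also [HS, §6]; [RZ, Thm. 6.30] in the Siegel case). *There is an inner form $I$ of $G$ with $I(\mathbf A_f)=J\times G(\mathbf A_f^p)$ and $I^{\rm ad}(\mathbf R)$ compact, such that ${\rm Ig}^{b_0}$ is equivariantly isomorphic to the profinite set*
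$$\Phi=I(\mathbf Q)\backslash I(\mathbf A_f).$$

## 2. The topological fundamental group of a generic curve

We need a weak Lefschetz theorem for $\pi_1^{\rm top}$; for theta divisors, a theorem of this kind is due to Shen [Sh]. We follow Grothendieck's argument for the homotopy sequence of a family with a section. To pass from finite to infinite coverings, we use M. Hall's theorem that finitely generated subgroups of free groups are closed in the profinite topology [Hal].

### 2.1. Families of curves

The *monodromy group* of a pointed $\Delta$-torsor is the stabilizer in $\Delta$ of the component containing the base point.

**Lemma 2.1.** *Let $B$ be a smooth connected variety over $C$. Let $\mathcal C\to B$ be a smooth projective family of geometrically connected curves, with a section $\sigma$. Let $\Omega$ be a $\Delta$-torsor on $\mathcal C^{\rm an}$, trivialized along $\sigma$. Then, for every $b\in B^{\rm an}$, the monodromy group $\Delta_b$ of $\Omega$ on $\mathcal C_b^{\rm an}$ equals the monodromy group of $\Omega$.*

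*Proof.* Fix $b$. Put $F=\pi_1^{\rm top}(\mathcal C_b,\sigma(b))$, and let $r:F\to\Delta$ be the monodromy homomorphism.

By (T1), there is a connected affinoid neighbourhood $N$ of $b$ such that the universal covering of $\mathcal C_b^{\rm an}$ extends to an $F$-torsor $E$ on $\mathcal C_N$, trivialized along $\sigma$. Shrinking $N$, we may assume that $\Omega|_{\mathcal C_N}$ is the push-out of $E$ by $r$, compatibly with the trivializations.

For $b'\in N$, let $F_{b'}\subset F$ be the monodromy group of $E$ on $\mathcal C_{b'}^{\rm an}$. It is finitely generated, and $\Delta_{b'}=r(F_{b'})$. We claim that $F_{b'}=F$.

Suppose not. By Hall's theorem, $F_{b'}$ lies in a proper subgroup $F'\subset F$ of finite index. Then $E/F'$ is a finite topological covering of $\mathcal C_N$, hence a finite étale covering. By relative GAGA [Kö], it comes from a smooth proper scheme over $\mathcal O(N)$. The Stein factorization of this scheme is étale, so all its geometric fibres have the same number of components.

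The fibre of $E/F'$ at $b$ is connected and has a rational point above $\sigma(b)$, so it is geometrically connected. The fibre at $b'$ has a section over $\mathcal C_{b'}$ and has degree $[F:F']>1$, so it is disconnected. This contradiction proves the claim.

Thus $b\mapsto\Delta_b$ is locally constant, hence constant, with value $\Lambda$ say. On each fibre, $\Omega/\Lambda$ has a unique section extending the given trivialization. Over $\mathcal C_N$ these sections are induced by $E$, so together they form a continuous section of $\Omega/\Lambda$. The monodromy group of $\Omega$ is therefore $\Lambda$. ∎

**Proposition 2.2.** *Let $V$ be a smooth connected variety of dimension $d\ge2$ over $C$. Let $f:V\to\mathbf P^d$ be a dominant morphism that is finite over the complement of a closed subset $R$ of codimension at least $2$. Let $a\in\mathbf P^d(C)\setminus R$ be a point over which $f$ is étale.*

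*Let $\eta$ be a Berkovich point of the space $\mathbf P^{d-1}$ of lines through $a$, lying over the generic point, and let $L_\eta$ be the corresponding line over $\mathcal H(\eta)$. Then $W=V\times_{\mathbf P^d}L_\eta$ is a smooth projective geometrically connected curve, and $\pi_1^{\rm top}(W)\to\pi_1^{\rm top}(V)$ is surjective.*

*Proof.* The blow-up of $V$ along $f^{-1}(a)$ is smooth and connected, and it maps to $\mathbf P^{d-1}$ with fibre $W$ at $\eta$. The exceptional divisor over a point $o\in f^{-1}(a)$ gives a section $\sigma$.

The projection of $R$ to $\mathbf P^{d-1}$ is not dense. By generic smoothness, there is therefore a dense open $B\subset\mathbf P^{d-1}$ over which we get a smooth projective family $\mathcal C\to B$. Its Stein factorization is connected and étale and has a section, so the fibres are geometrically connected.

Pull back the universal covering of $V^{\rm an}$ to $\mathcal C^{\rm an}$. It is trivial along $\sigma$, which is contracted to $o$. Its monodromy group is all of $\pi_1^{\rm top}(V)$, because $\mathcal C$ contains a dense Zariski open subset of $V$. Now apply Lemma 2.1 at $\eta$. ∎

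### 2.2. A curve avoiding the basic locus

Let $[Y]^{\rm nb}\subset[Y]$ be the inverse image of $\mathcal F^{\rm an}\setminus U$. It is compact and $H$-stable.

**Proposition 2.3.** *There is a point $w\in[Y]^{\rm nb}$ with the following property. Let $E$ be a topological covering of some $S_K^{\rm an}$, and let $s$ be a section of $E$ over $[Y]^{\rm nb}$. Then, for some $K'\subset K$, there is a section of $E$ over $S_{K'}^{\rm an}$ that agrees with $s$ at $w$.*

*Proof.* Let $\mathcal X$ be the closure of $S_{K_0}$ in the minimal compactification of $\mathscr S$. Let $Z\subset\mathcal X_k$ be the union of the boundary and the basic locus. By §1.3, $Z$ is closed of dimension at most $d-2$.

Choose a finite morphism $f:\mathcal X\to\mathbf P^d_O$. Choose $a\in\mathbf P^d(O)$ with reduction $\bar a\notin f(Z)$, and such that $f_C$ is étale over $a$. This is possible because a residue class is Zariski dense.

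Let $\eta$ be the Gauss point of the space $\mathbf P^{d-1}_O$ of lines through $a$. The line $L_\eta$ reduces to the generic line through $\bar a$. That line misses $f(Z)$, since the projection of $f(Z)$ from $\bar a$ has dimension at most $d-2$.

For $K'\subset K_0$, put $W_{K'}=S_{K'}\times_{\mathbf P^d}L_\eta$. Every point of $W_{K'}^{\rm an}$ has good, non-basic reduction. Proposition 2.2 applies with $R=f(\mathcal X_C\setminus S_{K_0})$. So $W_{K'}^{\rm an}$ is compact and connected, and its fundamental group surjects onto that of $S_{K'}^{\rm an}$.

The non-empty compact space $\widetilde W=\varprojlim W_{K'}^{\rm an}$ thus maps to $[Y]^{\rm nb}$. Take for $w$ any point of its image. By (T1), the restriction of $s$ to $\widetilde W$ comes from a section over some $W_{K'}^{\rm an}$. By the surjectivity on fundamental groups, that section extends to $S_{K'}^{\rm an}$. ∎

## 3. The fibres of the period map

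We now restrict the results of §1.4 to one connected component of the Shimura variety.

**Proposition 3.1.** *Let $\bar x$ be a geometric point of $\mathcal F$. Then $[Y_{\bar x}]$ is non-empty. Moreover:*

1. *If $\bar x$ is not basic, then $[Y_{\bar x}]$ is connected and every $\Delta$-torsor on it is trivial.*
2. *If $\bar x$ is basic, then every $H$-orbit in $[Y_{\bar x}]$ is dense.*

*Proof.* Let $b$ be the class of $\bar x$ and let $C'$ be its field.

(1) By (3), $[\mathbf Y_{\bar x}]$ is the Berkovich generic fibre of ${\rm Ig}^b\,\widehat\otimes_k\,O_{C'^\flat}$. Perfection does not change this space. By Theorem 1.3 and §1.1, it is a cofiltered limit of finite disjoint unions of compact contractible spaces, and it has the same components as ${\rm Ig}^b$. By (T1), every torsor on one of its components is trivial.

The space of locally constant functions on $[\mathbf Y_{\bar x}]$ is the multiplicity-free representation $\bigoplus_{\chi\in\Xi}\chi$ of $G(\mathbf A^p_f)$. The pull-back of each $e_\chi$ is a non-zero eigenfunction, so these pull-backs form a basis. Hence $\pi_0([\mathbf Y_{\bar x}])\to\pi_0$ is a homeomorphism, and $[Y_{\bar x}]$ is a single component.

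(2) By (3) and Theorem 1.4, we have $[\mathbf Y_{\bar x}]=\Phi$. By strong approximation, $I^{\rm sc}(\mathbf Q)H$ is dense in $I^{\rm sc}(\mathbf A_f)$. So the closures of the $H$-orbits in $\Phi$ are the fibres of the projection to the compact abelian group
$$A_I=I(\mathbf A_f)\big/\,\overline{I(\mathbf Q)\,\rho I^{\rm sc}(\mathbf A_f)}.$$
We must show that the induced map $A_I\to\pi_0$ is bijective. By the argument of (1), it suffices to identify $A_I$ with $G(\mathbf A_f)/\overline{G(\mathbf Q)_+}$, compatibly with $G(\mathbf A_f^p)$.

Let $H^0_{\rm ab}$ be the abelian cohomology of [Bo], which is the same for $G$ and its inner form $I$. For a field $L\supset\mathbf Q$, there is an exact sequence
$$G^{\rm sc}(L)\to G(L)\to H^0_{\rm ab}(L)\to H^1(L,G^{\rm sc}),$$
and likewise for $I$. By Kneser's theorem the last term is trivial at finite places. This identifies $G(\mathbf A_f)/\rho G^{\rm sc}(\mathbf A_f)$ with $I(\mathbf A_f)/\rho I^{\rm sc}(\mathbf A_f)$.

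Let $Z_G$ be the common centre. We have
$$G(\mathbf R)_+=Z_G(\mathbf R)\,\rho G^{\rm sc}(\mathbf R),\qquad I(\mathbf R)=Z_G(\mathbf R)\,\rho I^{\rm sc}(\mathbf R),$$
the second because $I^{\rm ad}(\mathbf R)$ is compact and hence connected. By the Hasse principle for simply connected groups, $G(\mathbf Q)_+$ and $I(\mathbf Q)$ therefore have the same image in $H^0_{\rm ab}(\mathbf Q)$. It consists of the classes whose real component comes from $Z_G(\mathbf R)$. This gives the required identification. ∎

**Corollary 3.2.** *Let $T\to\mathcal F$ be a compact analytic space over some $C'$. Every $H$-invariant locally constant function on $[Y_T]$ comes from a unique locally constant function on $T$.*

*Proof.* By Proposition 3.1, $[Y_T]\to T$ is a surjection of compact Hausdorff spaces, and the function is constant on its fibres. ∎

## 4. The Hecke action on topological coverings

In this section and the next, $\Omega$ is a $\Delta$-torsor on some $S_K^{\rm an}$. We use the same letter for its pull-backs.

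Hecke operators preserve the fibres of $q$, and $\Omega$ is trivial on the non-basic geometric fibres. Parallel transport in these fibres defines an action of $H$ over $[Y]^{\rm nb}$. We then use Proposition 2.3 to obtain an action everywhere.

**Proposition 4.1.** *The action of $H$ on $\widetilde S$ lifts to a continuous action on $\Omega$ that commutes with $\Delta$.*

*Proof. The action over $[Y]^{\rm nb}$.* Let $y\in[Y]^{\rm nb}$ and $h\in H$. Choose a geometric point $\bar x$ over $q(y)$, a point $\bar y\in[Y_{\bar x}]$ over $y$, and a section $s$ of $\Omega$ on $[Y_{\bar x}]$. Let
$$c_h:\Omega_y\to\Omega_{hy}$$
be the $\Delta$-equivariant bijection sending $s(\bar y)$ to $s(h\bar y)$.

Since $[Y_{\bar x}]$ is connected, $c_h$ does not depend on $s$. It is unchanged when the field of $\bar x$ is enlarged. By §1.2, any two choices of $(\bar x,\bar y)$ are dominated by a third. So $c_h$ is well defined, and these maps form an action of $H$.

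To check continuity, take $\bar x$ minimal. By (2) and (T1), $s$ extends to $[Y_N]$ for an étale neighbourhood $N$ of $\bar x$. The extension restricts to a section on every geometric fibre. Hence
$$c_h(s(z))=s(hz)$$
on the whole non-basic part of $[Y_N]$, and the action is continuous there. That part maps properly onto an $H$-stable neighbourhood of $y$ in $[Y]^{\rm nb}$, so the action is continuous near $y$.

*The action over $\widetilde S$.* Fix $h$. The torsors $\Omega$ and $h^*\Omega$ come from a common finite level, and $c_h$ is a section of the covering ${\rm Isom}_\Delta(\Omega,h^*\Omega)$ over $[Y]^{\rm nb}$. Proposition 2.3 gives an isomorphism
$$\phi_h:\Omega\to h^*\Omega$$
on $\widetilde S$, defined at finite level and equal to $c_h$ at $w$.

The fibre of $[Y]\to\mathcal F^{\rm an}$ through $w$ is connected and $H$-stable. So $\phi_h=c_h$ on this whole fibre, and the identity $\phi_{hh'}=h'^*\phi_h\circ\phi_{h'}$ holds at $w$. Each $S_{K'}^{\rm an}$ is connected, so two isomorphisms defined at finite level that agree at one point are equal. The identity therefore holds everywhere.

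Finally, the open subgroup $H\cap\rho^{-1}(K)$ has a tautological continuous action on $\Omega$. By the continuity of $c$, it agrees with $c_h$ at $w$ for $h$ near $1$. For such $h$ it agrees with $\phi_h$ everywhere. So the action $(\phi_h)$ is continuous. ∎

## 5. Descent to the flag variety

We keep the action just constructed. A compact analytic space $T\to\mathcal F$ over some $C'$ is called *split* if $\Omega$ has an $H$-invariant section over $[Y_T]$. By Corollary 3.2, two such sections differ by a locally constant function $T\to\Delta$. A point of $\mathcal F^{\rm an}$ is called split if its minimal geometric point is.

We first show that all points are split, by propagating invariant sections from the non-basic locus. We then glue these sections along projective lines.

### 5.1. Invariant sections on the fibres

Fix a compact generating set $Q$ of $H$.

**Lemma 5.1.** *Let $T\to B$ be a morphism of projective varieties over $C'$, with $T$ mapping to $\mathcal F$. Let $\bar b$ be a minimal geometric point of $B$. If $T_{\bar b}$ is split, then $T_N$ is split for some étale neighbourhood $N$ of $\bar b$.*

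*Proof.* By (2) and (T1), an invariant section extends to a section $s$ over some $[Y_{T_N}]$. The set
$$\{(h,y)\in Q\times[Y_{T_N}]\ :\ h\,s(y)\ne s(hy)\}$$
is open and closed, hence compact. Its inverse image over $\bar b$ is empty. By (2), it becomes empty after shrinking $N$. Then $s$ is invariant under $Q$, hence under $H$. ∎

**Proposition 5.2.** *Every geometric point of $\mathcal F$ is split.*

*Proof.* It is enough to treat minimal geometric points. Let $\Sigma\subset\mathcal F^{\rm an}$ be the set of split points. It is open by Lemma 5.1.

*The set $\Sigma$ contains the non-basic points.* At such a point, the sections of $\Omega$ on $[Y_{\bar x}]$ form a principal homogeneous $\Delta$-set, by Proposition 3.1. The group $H$ acts on it through a continuous homomorphism to $\Delta$, which is trivial by §1.3. In particular $q(w)\in\Sigma$, so $\Sigma$ is not empty.

*The complement of $\Sigma$ is open.* This complement lies in the open set $U$. It suffices to show that being split is constant on each connected affinoid domain $N\subset U$.

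Let $J_0\subset J$ be a compact open subgroup. The map $\mathcal M_N/J_0\to N$ is a surjective étale map of adic spaces. Choose finitely many connected affinoid open subspaces $N_i$ of its source whose images cover $N$. These images are compact and $N$ is connected, so we need only prove constancy on each of them.

Let $D$ be a connected component of the $J_0$-torsor over $N_i$. It is a cofiltered limit of connected finite étale coverings of $N_i$. Thus $[D]$ is connected, and every geometric point of $N_i$ lifts to $D$. By (3) and Theorem 1.4,
$$[\mathbf Y_D]=\Phi\times[D].$$
The map from this space to $\pi_0$ is constant along $[D]$. Hence $[Y_D]=\Phi'\times[D]$ for a closed $H$-stable subset $\Phi'\subset\Phi$. The slices $\Phi'\times\{t\}$ are the corresponding geometric fibres of $q$.

Let $t_0\in[D]$. Since $\Phi'$ is profinite, $\Omega$ has a section on $\Phi'\times\{t_0\}$. By (T1), it extends to a section $s$ on $\Phi'\times T_0$ for a neighbourhood $T_0$ of $t_0$. Write
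$$h\,s(z,t)=s(hz,t)\,\gamma(h,z,t),$$
where $\gamma$ is continuous with values in $\Delta$. As $Q\times\Phi'$ is compact, we can shrink $T_0$ so that $\gamma(h,z,t)$ is independent of $t$ for all $(h,z)\in Q\times\Phi'$.

An invariant section on $\Phi'\times\{t\}$ is the same as a locally constant function $u:\Phi'\to\Delta$ such that
$$u(hz)=\gamma(h,z,t)\,u(z)\qquad(h\in Q,\ z\in\Phi').$$
Its existence is thus independent of $t\in T_0$. Since $[D]$ is connected, it is independent of $t\in[D]$.

So $\Sigma$ is non-empty, open and closed in the connected space $\mathcal F^{\rm an}$. ∎

### 5.2. Gluing along projective lines

Fix a Borel subgroup $B_0\subset G_{C'}$. Let $P_1,\dots,P_r$ be parabolic subgroups containing $B_0$, each of semisimple rank one. The associated *Bott–Samelson variety* of length $r$ is
$$P_1\times^{B_0}\cdots\times^{B_0}P_r/B_0.$$
It is smooth, projective and connected. For $r\ge1$ it maps onto $P_1/B_0\simeq\mathbf P^1$, and the geometric fibres are Bott–Samelson varieties of length $r-1$.

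**Proposition 5.3.** *Every Bott–Samelson variety $T$ over any $C'$, with any morphism to $\mathcal F$, is split.*

*Proof.* We use induction on $r$. The case $r=0$ is Proposition 5.2.

Let $r\ge1$. The geometric fibres of $T\to\mathbf P^1$ are split by induction. By Lemma 5.1, there are finitely many étale neighbourhoods $N_i$, whose interiors $N_i^\circ$ cover $\mathbf P^1$, and invariant sections $s_i$ over $[Y_{T_{N_i}}]$.

Over $N_i\times_{\mathbf P^1}N_j$, write $s_j=s_i\delta_{ij}$. By Corollary 3.2 and the connectedness of the fibres of $T\to\mathbf P^1$, each $\delta_{ij}$ is a locally constant function on $N_i\times_{\mathbf P^1}N_j$. These functions form a cocycle for the étale covering $(N_i^\circ)$.

By Proposition 1.1, we have $\delta_{ij}=\delta_i\delta_j^{-1}$ for locally constant functions $\delta_i:N_i^\circ\to\Delta$. The invariant sections $s_i\delta_i$ then agree on the fibre products.

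Choose finitely many affinoid domains in the $N_i^\circ$ whose images still cover $\mathbf P^1$. By §1.2 and (T2), the sections $s_i\delta_i$ over these domains descend to a section over $[Y_T]$. It is invariant because its pull-back is. ∎

### 5.3. The main theorem

**Theorem 5.4.** *Assume $(*)$, which holds in particular if $\dim X\ge3$. For every neat $K$, the group $\pi_1^{\rm top}(S_K)$ is finite. The universal topological covering of $S_K$ is $S_{K'}$ for an open subgroup $K'\subset K$.*

*Proof.* Take for $\Omega$ the universal covering of $S_K^{\rm an}$, with $\Delta=\pi_1^{\rm top}(S_K)$.

Let $T$ be the Bott–Samelson variety over $C$ attached to a reduced expression of the longest element of the Weyl group. It maps birationally onto $G/B_0$, and hence onto $\mathcal F$ with geometrically connected fibres. So $[Y_T]\to[Y]$ is surjective with connected fibres.

By Proposition 5.3 and (T2), $\Omega$ has a section over $[Y]$. By Proposition 2.3, it has a section over $S_{K_1}^{\rm an}$ for some open $K_1\subset K$, which we may take to be normal.

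This section is a morphism $S_{K_1}^{\rm an}\to\Omega$ of étale coverings of $S_K^{\rm an}$. It is surjective because $\Omega$ is connected. Thus $\Delta$ is finite, and $\Omega$ is the quotient of $S_{K_1}^{\rm an}$ by a subgroup of ${\rm Gal}(S_{K_1}/S_K)\subset K/K_1$. Take for $K'$ the inverse image of that subgroup in $K$. ∎

Every component of ${\rm Sh}_K$ belongs to a tower $(S_K)$, so this proves the first statement of the introduction.

*Remark.* Hypothesis $(*)$ enters only through Proposition 2.3, and the theorem is false for curves. A modular curve of level $\Gamma_0(p)\cap\Gamma(N)$, with $N$ large and prime to $p$, reduces to two components meeting at all the supersingular points. Its topological fundamental group is infinite.

## 6. The tempered fundamental group

We say that $S_K$ has the *congruence subgroup property* if each of its connected finite étale coverings is dominated by some $S_{K'}$. This holds if $G^{\rm der}$ is simply connected, isotropic over $\mathbf Q$ and of real rank at least two. Indeed, the congruence kernel is then central by Raghunathan's theorem, and the metaplectic kernel is trivial for groups of Hermitian type; see the survey [PR]. In particular, the property holds for Siegel modular varieties with $g\ge2$ [BMS] and for Hilbert modular varieties of dimension at least two.

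**Theorem 6.1.** *Assume $(*)$, and assume that $S_K$ has the congruence subgroup property. Then every connected tempered covering of $S_K$ is finite, and*
$$\pi_1^{\rm temp}(S_K)\to\pi_1^{\rm alg}(S_K)$$
*is an isomorphism of topological groups.*

*Proof.* The $S_{K'}$ with $K'$ open and normal in $K$ are cofinal among the finite Galois coverings of $S_K$. By Theorem 5.4, their universal topological coverings are again finite. Now apply (1). ∎

**Corollary 6.2.** *Let $g\ge2$ and $N\ge3$, and let $p$ be any prime. Then $\mathcal A_{g,N}^{\rm an}$ is simply connected, and*
$$\pi_1^{\rm temp}(\mathcal A_{g,N})\simeq\ker\big({\rm Sp}_{2g}(\widehat{\mathbf Z})\to{\rm Sp}_{2g}(\mathbf Z/N)\big).$$

*Proof.* The dimension $g(g+1)/2$ is at least $3$. The formula follows from Theorem 6.1 and [BMS].

By Theorem 5.4, the universal topological covering is finite. It corresponds to a normal subgroup $\Gamma'$ of finite index in the principal congruence subgroup $\Gamma(N)$. By §1.1, it extends to a topological covering of a smooth projective toroidal compactification, so it is unramified along the boundary.

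The loops around the boundary divisors include all the ${\rm Sp}_{2g}(\mathbf Z)$-conjugates of the $N$-th power of an elementary transvection. These generate $\Gamma(N)$ [Me]. Hence $\Gamma'=\Gamma(N)$. ∎

*Remark.* By [Be3], the dual complex of a projective strictly semistable model is homotopy equivalent to the Berkovich space of its generic fibre. So every such model of a smooth compactification of $\mathcal A_{g,N}$ has a simply connected dual complex, whatever power of $p$ divides $N$.

**Corollary 6.3.** *For every odd prime $p$, there are connected Shimura varieties over $\mathbf C_p$ of dimensions $12$ and $16$ whose tempered fundamental groups are isomorphic.*

*Proof.* Choose an imaginary quadratic field in which $p$ is unramified. Over it, take the diagonal Hermitian forms with entries $\pm1$ and signatures $(2,6)$ and $(4,4)$. They have the same rank and determinant, so they are isometric over $\mathbf A_f$.

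Let $G_1$ and $G_2$ be their groups of unitary similitudes. Identify $G_1(\mathbf A_f)$ with $G_2(\mathbf A_f)$, and choose a level $K$ that is neat for both. The neutral components of the two Shimura varieties have dimensions $12$ and $16$, and both satisfy the hypotheses of Theorem 6.1. By strong approximation, both tempered groups are isomorphic to
$$K\cap G_1^{\rm der}(\mathbf A_f)=K\cap G_2^{\rm der}(\mathbf A_f).\qquad∎$$
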